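\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fR}{\mathfrak R}
\newcommand{\sR}{\mathsf R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Height Fluctuations of Lozenge Tilings from Local Statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

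\begin{document}

\begin{abstract}
We give a short proof of Huang's theorem that the height fluctuations of a
uniformly random lozenge tiling of a polygon converge to the Gaussian free
field in the liquid region. The proof does not need his two nondegeneracy
assumptions. It also covers non-polygonal domains whose limit shape freezes
along the whole boundary of the liquid region.

We compute no asymptotics outside the liquid region. Inside it, the known
convergence of local statistics implies that the response of the mean height to
a change of boundary values is asymptotically harmonic. The boundary condition
and the vanishing of higher cumulants follow from two inequalities that hold in
every finite domain.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A lozenge tiling of a simply connected domain is the projection of a stepped
surface, and so it is described by a height function. When the domain is large
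and the tiling is uniformly random, the rescaled height function is close to a
deterministic limit shape \cite{CKP}. The limit shape may have flat facets.
Between them lies the liquid region, where all three kinds of lozenge occur.

Kenyon and Okounkov \cite{KO} equipped the liquid region with a conformal
structure, and predicted that the height fluctuations converge to the Dirichlet
Gaussian free field of that structure. Huang \cite{H} recently proved this for
polygons whose sides run cyclically through the three lattice directions,
provided that the liquid region is connected and no interior height is forced.
We reprove his theorem, in a more general form, without any analysis of the
arctic boundary.

\subsection{Approaches to Gaussian free field fluctuations}

We recall the main earlier methods; \cite{G} contains a survey.

\emph{Exact formulas and loop equations.}
Special polygons can be treated with contour integrals \cite{P}, Schur
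generating functions \cite{BG}, or loop equations \cite{H20,BGG}. These methods
depend on the shape of the polygon.

\emph{Discrete complex analysis and spanning trees.}
One can instead view the inverse Kasteleyn matrix as a discrete holomorphic
function \cite{K01,K08,CLR}, or the height as the winding of a spanning tree
\cite{BLR}. These methods need special boundary conditions or a well controlled
embedding of the graph.

\emph{A global parametrix.}
To our knowledge \cite{H} contains the only earlier proof for general polygons.
It approximates the inverse Kasteleyn matrix on the whole polygon by contour
integrals. There are thirteen local regimes, each with its own steepest descent
analysis, and the resulting formulas must be matched on their overlaps.

\emph{Our approach.}
We take as input Aggarwal's theorem \cite{A} on the local statistics at a liquid
point, which \cite{H} does not use. That theorem concerns a bounded number of
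lozenges and has no rate of convergence, whereas the correlations between
distant lozenges that produce the free field are of order $n^{-2}$. We bridge
this gap by positivity. The price is that we do not obtain the asymptotics of
the inverse Kasteleyn matrix near the arctic boundary, which \cite{H} also
provides.

\section{Main Results}

\subsection{Lozenge tilings and dimer models}

Let $e_1,e_2,e_3$ be unit vectors in the plane with sum zero. The letters
$(k,i,j)$ stand for a cyclic permutation of $(1,2,3)$. Put $v_k=e_i-e_j$. The
vectors $v_k$ generate the triangular lattice $\bT$, whose points we call
\emph{sites}.

The centers of its triangles form the honeycomb graph. The white vertices are
the points of $\bT+e_1$, and the black vertices those of $\bT-e_1$. A white
vertex $w$ is joined to $w+e_k$ by an edge of \emph{type} $k$. The hexagon
around a site $f$ has white vertices $f+e_k$ and black vertices $f-e_k$. The
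segment from $f$ to $f+v_k$ is crossed by the edge from $f+e_i$ to $f-e_j$.

A \emph{domain} is a finite simply connected union of triangles. Its lozenge
tilings are the perfect matchings of the corresponding subgraph of the
honeycomb. The \emph{height function} of a tiling is defined by
\begin{equation}\label{e:height}
h(f+v_k)-h(f)=\one_e-\tfrac13 ,
\end{equation}
where $\one_e$ indicates that the edge $e$ crossing this segment is in the
matching. We fix $h$ at one boundary site, which fixes it on the whole boundary,
and we extend it affinely to each triangle. A site is \emph{interior} if its six
triangles lie in the domain.

Height functions with given boundary values form a distributive lattice. Hence,
under the uniform measure, increasing functions of $h$ have nonnegative
covariance, by the FKG inequality \cite{FKG}. If $h\le h'$, one can pass from
$h$ to $h'$ by \emph{flips}, each of which raises one site by $1$.

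\subsection{Limit shapes and liquid region}

Let $\fR$ be a bounded simply connected open set whose boundary is a piecewise
smooth simple curve. Let $\sR_n$ be tileable domains such that $n^{-1}\sR_n$
converges to $\fR$ and the rescaled boundary heights converge. We write $\bP$
for the uniform measure on tilings of $\sR_n$.

\begin{theorem}[{\cite[Theorems 1.1 and 4.3]{CKP}}]\label{t:ckp}
Let $H$ be the maximizer of the entropy functional with the limiting boundary
values. For each $\varepsilon>0$ there is $c>0$ such that, for large $n$,
\[
\bP\Big(\max_f|h(f)-nH(f/n)|>\varepsilon n\Big)\le e^{-cn^2}.
\]
\end{theorem}

Set $\theta_k=\pi(\partial_{v_k}H+\frac13)$. These numbers are nonnegative and
sum to $\pi$. The \emph{liquid region} $\fL$ is the open set on which $H$ is
$C^1$ and all $\theta_k$ are positive. The function $H$ is smooth there.

\begin{assumption}\label{a:frozen}
Each component of $\fL$ is simply connected, and $\min_k\theta_k(x)\to0$ as
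$x\in\fL$ approaches $\partial\fL$.
\end{assumption}

\begin{theorem}[{\cite[Theorems 6.13 and 7.5]{ADPZ}}]\label{t:adpz}
Suppose that $\fR$ is a polygon with $3d\ge6$ sides, whose directions run
cyclically through the three lattice directions as its boundary is traversed
counterclockwise, and that $\sR_n=n\fR$. Then Assumption~\ref{a:frozen} holds.
\end{theorem}

\subsection{Kenyon--Okounkov conformal structure}

For $x\in\fL$, let $t=t(x)=(t_1,t_2,t_3)$ be the side vectors of a triangle with
angles $\theta_k(x)$. More precisely,
\[
t_1+t_2+t_3=0,\qquad \arg(-t_i/t_j)=\theta_k,\qquad t_1t_2t_3=1 .
\]
This determines $t$ up to a cube root of unity, whose choice will not matter.
For $y=\sum a_ke_k$ with integers $a_k$, we write $t^y=\prod t_k^{a_k}$.

Let $\ell=\ell_x$ be the real linear map with $\ell(v_k)=t_k$. A function on
$\fL$ is \emph{holomorphic} if its differential at each $x$ is a complex
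multiple of $\ell_x$. \emph{Harmonic} will always refer to this structure. For
real $U$, we denote by $2\partial U$ the complex multiple of $\ell$ whose real
part is $dU$. The complex Burgers equation can be stated as follows.

\begin{theorem}[{\cite[Theorem 1]{KO}}]\label{t:ko}
The nowhere real function $\xi=t_1/t_2=t^{v_3}$ is holomorphic on $\fL$.
\end{theorem}

Let $\phi$ map each component of $\fL$ conformally onto the upper half-plane.
For $x,y$ in the same component, put
\[
\cG(x,y)=\frac1{2\pi}\ln\left|\frac{\phi(x)-\overline{\phi(y)}}{\phi(x)-\phi(y)}\right| .
\]
For $x,y$ in different components, put $\cG(x,y)=0$.

\subsection{Local statistics}

Let $\mu_t$ be the ergodic Gibbs measure on tilings of the plane in which edges
of type $k$ have probability $\theta_k/\pi$. Its edge probabilities are given by
\eqref{e:det} below, with a translation invariant inverse $K_t^{-1}$ of the
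adjacency matrix of the honeycomb. By \cite{KOS} (see also
\cite[Section 2]{K08}),
\begin{gather}
K_t^{-1}(b,w)=\frac1\pi\Im\frac{t^{b-w}}{\ell(b-w)}
 +O\Big(\frac{|t^{b-w}|}{|b-w|^2}\Big),\label{e:asym}\\
-K_t^{-1}(-e_k,e_k)=J_k(t):=\frac{\sin\theta_i\sin\theta_j}{\pi\sin\theta_k}.
\label{e:Jt}
\end{gather}
In particular $|\Im\xi|=\pi J_2(t)$. Choosing $k$ with the largest
$\sin\theta_k$ shows that
\begin{equation}\label{e:minJ}
\min_kJ_k(t)\le\min_k\theta_k .
\end{equation}

\begin{theorem}[{\cite[Theorem 1.5]{A}}]\label{t:local}
If $f_n$ are sites with $f_n/n\to x\in\fL$, then the uniform tiling of $\sR_n$,
translated by $-f_n$, converges locally in law to $\mu_{t(x)}$.
\end{theorem}

We also use this theorem in the following setting. Let $Q\subset\fL$ be a closed
convex hexagon with sides parallel to the $v_k$, and let $Q_n\subset nQ$ be
lattice hexagons approximating $nQ$. Prescribe heights on $\partial Q_n$ that
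are within $o(n)$ of $nH(\cdot/n)$. The limit shape is then $H|_Q$, so the local
limit at an interior point $x$ of $Q$ is again $\mu_{t(x)}$. (To obtain a
tileable domain, attach a lattice triangle to each maximal run of segments of
$\partial Q_n$ crossed by lozenges. These triangles have size $o(n)$ and their
tiling is forced.)

\subsection{Main results}

Write $h_n^\circ(x)=h(nx)-\E h(nx)$.

\begin{theorem}\label{t:main}
Under Assumption~\ref{a:frozen}, for all pairwise distinct
$x_1,\dots,x_m\in\fL$,
\begin{equation}\label{e:main}
\lim_{n\to\infty}\pi^{m/2}\,\E\big[h_n^\circ(x_1)\cdots h_n^\circ(x_m)\big]
=\sum_{\text{pairings of }\{1,\dots,m\}}\ \prod_{\text{pairs }\{a,b\}}\cG(x_a,x_b).
\end{equation}
\end{theorem}

\begin{corollary}\label{c:polygon}
The limit \eqref{e:main} holds for every polygon as in Theorem~\ref{t:adpz}.
\end{corollary}

\begin{remark}
Corollary~\ref{c:polygon} contains \cite[Theorem 2.8]{H}. To compare notation,
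identify $v_1,v_2,v_3$ with $(1,0),(0,1),(-1,-1)$. The height function there is
$-h$ plus a deterministic affine function, and its complex slope $\mathsf f$
satisfies $(t_1:t_2:t_3)=(1+\mathsf f:-\mathsf f:-1)$. The theorem there is to
be read, as in its proof, for heights not divided by $n$. When $\fL$ is
disconnected, \eqref{e:main} gives independent fields on the components, as
anticipated in \cite[Remark 2.7]{H}.
\end{remark}

\section{Proof Strategy}

\subsection{Kasteleyn theory}

Call a finite subgraph $\Gamma$ of the honeycomb \emph{filled} if it contains
every vertex and edge enclosed by one of its cycles. The graph of a domain is
filled. A vertex of $\Gamma$ is \emph{exterior} if it lies strictly inside no
cycle of $\Gamma$. In a filled graph, every vertex of degree less than three is
exterior. We denote by $K$ the adjacency matrix, with rows indexed by white
vertices.

\begin{lemma}\label{l:kast}
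Let $\Gamma'$ be obtained from a filled graph by deleting any set of exterior
vertices and, possibly, two vertices of one hexagon. Suppose that $\Gamma'$ has
equally many white and black vertices. Then $|\det K|$ counts the perfect
matchings of $\Gamma'$. If there is one, then distinct edges
$w_1b_1,\dots,w_rb_r$ all belong to a uniform matching with probability
\begin{equation}\label{e:det}
\det\big(K^{-1}(b_l,w_{l'})\big)_{l,l'=1}^r .
\end{equation}
\end{lemma}

\begin{proof}
A cycle of $\Gamma'$ encloses zero or two of the deleted vertices. So a cycle
that alternates between two matchings encloses an even number of honeycomb
vertices, and therefore has length $2$ modulo $4$. Hence all matchings have the
same sign in $\det K$, and \eqref{e:det} follows as in \cite{K97}.
\end{proof}

For a filled graph containing the hexagon around $f$, define
\[
J_k(f)=-K^{-1}(f-e_k,f+e_k).
\]
By Lemma~\ref{l:kast}, $|J_k(f)|$ is the number of matchings with $f\pm e_k$
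deleted, divided by the total number of matchings. With $w_k=f+e_k$ and
$b_k=f-e_k$, formula \eqref{e:det} gives
\begin{equation}\label{e:Jprob}
J_2(f)\,\bP(w_3b_1)=\Cov(\one_{w_2b_1},\one_{w_3b_2}),
\end{equation}
and similarly for $J_1$ and $J_3$. So $J_k$ is determined by local statistics.

\subsection{Proof ideas and outline}

We show that $\Cov(h(q),h(p))$ converges to a nonnegative harmonic function of
$q$ that vanishes on $\partial\fL$ and has the correct singularity at $p$.

\emph{The boundary condition.}
In any domain of diameter $O(n)$, the average of $\Cov(h(q),h(p))$ over $q$ is
at most a constant times $|J_k(p)|$, for each $k$
(Proposition~\ref{p:cov}). This bound involves only the local statistics at $p$.
By \eqref{e:minJ} it is small when $p$ is a liquid point close to $\partial\fL$.
It replaces all estimates in the frozen region and on the arctic boundary.

\emph{Higher cumulants.}
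A zero-free region of Lee--Yang type bounds every joint cumulant of heights by
covariances (Proposition~\ref{p:cum}).

\emph{Harmonicity.}
By monotone coupling, the effect of a distant perturbation on a small hexagon is
a positive combination of the effects of single flips on its boundary. One flip
changes $K^{-1}$ by a rank one matrix $G(b)F(w)$. Probabilities lie between $0$
and $1$ even after four vertices are deleted, and this forces $F$ and $G$ to
look locally like plane waves (Section~\ref{s:local}). The conclusion holds with
a small \emph{relative} error, however small $F$ and $G$ are, so no rate is
needed in Theorem~\ref{t:local}. It yields approximate Cauchy--Riemann equations
for each flip, and positivity lets us add up the errors
(Section~\ref{s:response}).

\emph{The singularity.}
An exact conservation law gives the coefficient of the logarithm. This is done
in Section~\ref{s:gff}, where the proof is completed.

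\subsection{Related work}

The computation behind Proposition~\ref{p:cov} is that of Luby, Randall and
Sinclair \cite{LRS} and Wilson \cite{W} for tower moves. Laslier and Toninelli
\cite{LT} found the gradient structure of such dynamics and computed their
mobility, which is closely related to $J_k$. Cumulant bounds were derived from
the Lee--Yang property by Newman \cite{N}. We have not found
Lemma~\ref{l:zero} in the literature; its proof is an angle count in the style
of the index arguments of \cite{GGT}.

Closed forms built from a solution on white vertices and a solution on black
vertices are central to \cite{KS,K08,CLR}. The effect of bounded changes of the
boundary is studied in \cite{O,L}. Naddaf and Spencer \cite{NS} obtained
Gaussian limits of gradient fields by homogenizing a linear response equation,
and Kenyon \cite{K01} identified height moments through their harmonicity.

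\subsection{Notation}

Constants $c,C$ may change from line to line and never depend on $n$. Joint
cumulants are denoted by $\kappa$. Area is normalized so that $\bT$ has one site
per unit area. A function on the sites of $\sR_n$ is also regarded as a function
of $x=f/n$, extended affinely to triangles.

\section{Covariance and Cumulant Inequalities}\label{s:ineq}

The two results of this section hold in every tileable domain.

\begin{proposition}\label{p:cov}
Suppose that the domain meets $N$ lattice lines parallel to $v_k$. Then, for
every interior site $p$,
\[
\sum_q\Cov(h(q),h(p))\le N^2\,|J_k(p)| .
\]
\end{proposition}

\begin{proposition}\label{p:cum}
Let $Y=h(p_1)+\dots+h(p_m)$. For each site $q$, the function
\[
R_Y(z,q)=\frac{\E[h(q)e^{zY}]}{\E e^{zY}}-\E h(q)=\sum_{r\ge1}a_r^Y(q)z^r
\]
is holomorphic in $|z|<\pi/m$, and
$|a^Y_r(q)|\le r(m/\pi)^{r-1}\Cov(h(q),Y)$. Moreover,
\begin{equation}\label{e:cum}
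\big|\kappa\big(h(q),h(p_1),\dots,h(p_m)\big)\big|
\le C_m\sum_{l=1}^m\Cov(h(q),h(p_l)).
\end{equation}
\end{proposition}

\subsection{Resampling a lattice line}

\begin{proof}[Proof of Proposition~\ref{p:cov}]
Take $k=3$. Let $I=\{g_1,\dots,g_r\}$, with $g_l=g_0+lv_3$, be a maximal run of
interior sites. The heights at $g_0$ and $g_{r+1}$ are deterministic. For
$0\le l\le r$, the two common neighbors of $g_l$ and $g_{l+1}$ are $g_l-v_1$ and
$g_l-v_2$. Let $A_l$ be the smaller and $B_l$ the larger of their heights. By
\eqref{e:height}, if $a$ is either of these heights, then
\begin{equation}\label{e:apex}
h(g_l)-a\in\{-\tfrac13,\tfrac23\},\qquad
h(g_{l+1})-a\in\{-\tfrac23,\tfrac13\}.
\end{equation}

Condition on the heights outside $I$. The sequences $A_l$ and $B_l$ have
increments in $\{-\frac13,\frac23\}$. It follows that the largest and smallest
allowed configurations on $I$ are
\[
h^+(g_l)=\min(A_{l-1}+\tfrac13,\;c_l^+),\qquad
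h^-(g_l)=\max(B_l-\tfrac13,\;c_l^-),
\]
where $c_l^\pm$ are the deterministic bounds imposed along the line by $h(g_0)$
and $h(g_{r+1})$.

Call $g_l$ \emph{free} if $h^+(g_l)\ne h^-(g_l)$; the difference is then $1$. If
$g_l$ and $g_{l+1}$ are both free, then \eqref{e:apex} gives
$h^-(g_{l+1})-h^-(g_l)=-\frac13$. Hence on each maximal block of free sites,
$h-h^-$ has the form $0\cdots01\cdots1$. The positions of these steps are
uniform and independent. Therefore $\Sigma_I=\sum_lh(g_l)$ has conditional mean
$\frac12\sum_l(h^++h^-)(g_l)$.

If $p$ is the $\alpha$-th site of a block of $\alpha+\beta-1$ free sites, put
$X=\alpha\beta/(\alpha+\beta)$. If $p$ is not free, put $X=0$. For $p\in I$, the
conditional covariance of $\Sigma_I$ and $h(p)$ is $X/2$. For $p\notin I$, it is
zero.

The formulas for $h^\pm$ show that
\[
\sum_{l=0}^r(A_l+B_l)-\sum_{l=1}^r(h^++h^-)(g_l)
\]
is an increasing function of $h$. By the FKG inequality,
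\[
2\Cov(\Sigma_I,h(p))\le\sum_{l=0}^r\Cov(A_l+B_l,h(p))+\one_{p\in I}\,\E X .
\]
Let $\varphi(s)$ be the sum of $\Cov(h(q),h(p))$ over the sites $q$ on the
$s$-th line, and let $p$ lie on line $s_0$. Sum the last inequality over the
runs of line $s$. Each site of an adjacent line occurs at most once, and all
covariances are nonnegative. Thus
\[
2\varphi(s)\le\varphi(s-1)+\varphi(s+1)+\one_{s=s_0}\,\E X .
\]
Since $\varphi$ vanishes outside $N$ consecutive lines, the maximum principle
gives $\varphi\le N\,\E X$.

It remains to show that $\E X\le|J_3(p)|$. Fix the heights outside the block of
$p$. Of the $\alpha+\beta$ completions, $\alpha$ have $h(p)=h^+(p)$ and $\beta$
have $h(p)=h^-(p)$. Choose one of each kind. Use the first on the sites before
$p$ and the three segments at $p$ on that side, and the second on the other
side. By \eqref{e:apex}, no side of the two triangles $p\pm e_3$ is then crossed
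by a matched edge, while every other triangle is matched once. The resulting
matching determines all heights except $h(p)$, so it determines the data we
started from. Hence the number of matchings with $p\pm e_3$ deleted is at least
$\E X$ times the number of tilings.
\end{proof}

\subsection{A zero-free region}

\begin{lemma}\label{l:zero}
If $\big|\sum_l\Im z_l\big|+\sum_l|\Im z_l|<2\pi$, then
$\E\exp\big(\sum_lz_lh(p_l)\big)\ne0$.
\end{lemma}

\begin{proof}
Join each $p_l$ to the boundary by a lattice path, and sum \eqref{e:height}
along it. This writes the expectation as a nonzero multiple of a partition
function $Z$ with complex edge weights. The alternating product of the weights
around a cycle is $\exp(\pm\sum z_l)$, where the sum runs over the enclosed
$p_l$.

Suppose that $Z=0$. Let $\Gamma$ be a minimal subgraph that has a perfect
matching and has partition function zero. Then $\Gamma$ is connected. Let
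$\omega_e$ be the total weight of its matchings that contain $e$. If
$\omega_e=0$, then deleting $e$ and deleting the two ends of $e$ both give
partition function zero. One of these two graphs has a perfect matching, which
contradicts minimality. Hence
\[
\omega_e\ne0\ \text{ for every edge }e,\qquad
\sum_{e\ni v}\omega_e=0\ \text{ for every vertex }v .
\]
In particular every edge lies in a perfect matching. So $\Gamma$ has no cut
vertex, and each face is bounded by a cycle. Let $\alpha_{\mathsf F}$ be the sum
of $\Im z_l$ over the $p_l$ enclosed by the cycle bounding the face $\mathsf F$.
The hypothesis gives $\sum_{\mathsf F}|\alpha_{\mathsf F}|<2\pi$, where the
outer face is included.

Choose Kasteleyn signs on $\Gamma$, so that their product around a face of
length $2r$ is $(-1)^{r+1}$. This also holds for the outer face, because the
number of vertices is even. The signed weighted matrix $K_\Gamma$ is singular,
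so its adjugate has rank one. Therefore $\omega_{wb}=F(w)K_\Gamma(w,b)G(b)$ for
some functions $F$ and $G$. For a face with consecutive edges $1,\dots,2r$, it
follows that
\begin{equation}\label{e:face}
\arg\prod_{l=1}^r\Big(-\frac{\omega_{2l-1}}{\omega_{2l}}\Big)
\equiv\pi\pm\alpha_{\mathsf F}\pmod{2\pi}.
\end{equation}

At a corner formed by edges $e$ and $e'$, let $\gamma\in[0,\pi]$ be the angle
between $\omega_e$ and $-\omega_{e'}$. Apply \eqref{e:face} once to the black
corners and once to the white corners of $\mathsf F$. This shows that the angles
$\gamma$ in $\mathsf F$ sum to at least $2\pi-2|\alpha_{\mathsf F}|$.

At a vertex, the numbers $\omega_e$ sum to zero, so they lie in no open
half-plane. Hence the angles $\pi-\gamma$ at the vertex sum to at least $2\pi$.
If $\Gamma$ has $n_0$ vertices, $n_1$ edges and $n_2$ faces, we obtain
\[
2\pi n_2-2\sum_{\mathsf F}|\alpha_{\mathsf F}|\le\sum\gamma\le2\pi n_1-2\pi n_0 .
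\]
By Euler's formula, $\sum_{\mathsf F}|\alpha_{\mathsf F}|\ge2\pi$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cum}]
Holomorphy follows from Lemma~\ref{l:zero}. Let $0\le\Im z<\pi/m$, and let $h_0$
be the smallest possible value of $h(q)$. By Lemma~\ref{l:zero}, the polynomial
$y\mapsto\E[e^{zY}y^{h(q)-h_0}]$ has no nonzero root with argument in
$(-\pi,\pi-m\Im z)$. So its roots $y_l$ lie in the closed upper half-plane, and
\[
\Im R_Y(z,q)=\sum_l\Im\frac1{1-y_l}\ge0 .
\]
We now use Rogosinski's argument for typically real functions. For
$\rho<\pi/m$,
\[
a_r^Y\rho^r=\frac2\pi\int_0^\pi\Im R_Y(\rho e^{i\vartheta},q)\sin r\vartheta\,d\vartheta .
\]
Since $|\sin r\vartheta|\le r\sin\vartheta$ on $[0,\pi]$, we get
$|a^Y_r|\rho^r\le r\rho\,a^Y_1$. Also $a_1^Y=\Cov(h(q),Y)$, so the bound on
$a_r^Y$ follows.

Finally, $r!\,a_r^Y=\kappa(h(q),Y,\dots,Y)$. With $Y_S=\sum_{l\in S}h(p_l)$,
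polarization gives
\begin{equation}\label{e:polar}
\kappa\big(h(q),h(p_1),\dots,h(p_m)\big)
=\sum_{\emptyset\ne S\subset\{1,\dots,m\}}(-1)^{m-|S|}\,a_m^{Y_S}(q),
\end{equation}
which proves \eqref{e:cum}.
\end{proof}

\section{Local Form of the Inverse Kasteleyn Matrix}\label{s:local}

In this section $\Gamma_n$ are filled graphs whose uniform matchings converge
locally, around the origin, to $\mu_t$. Their adjacency matrices are $K_n$. We
write $w_k=e_k$ and $b_k=-e_k$ for the vertices of the hexagon around the
origin.

\begin{lemma}\label{l:entries}
We have $J_k(0)\to J_k(t)$. Moreover, $K_n^{-1}(b_k,w)\to K_t^{-1}(b_k,w)$ for
every white vertex $w$ outside some finite set.
\end{lemma}

\begin{lemma}\label{l:wave}
Let $G_n=K_n^{-1}(\cdot,w^*_n)$, where $w_n^*$ is an exterior vertex of
$\Gamma_n$. Suppose that there is a fixed finite set on which no $G_n$ vanishes
identically. Then, along a subsequence, suitable real multiples of $G_n$
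converge pointwise to
\[
G(b)=\Re\big(g(b)\,t^b\big),
\]
where $g\not\equiv0$ is a complex-valued affine function on the plane. The same
holds for rows $K_n^{-1}(b_n^*,\cdot)$ with $b_n^*$ exterior, the limit being
$\Re(\tilde g(w)\,t^{-w})$ with $\tilde g\not\equiv0$ affine.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:entries}]
The first claim follows from \eqref{e:Jprob}. For the second, put
\[
\mathbf g_n(b)=\big(K_n^{-1}(b,w_k)\big)_{k=1}^3,\qquad
\mathbf f_n(w)=\big(K_n^{-1}(b_k,w)\big)_{k=1}^3,
\]
and define $\mathbf g,\mathbf f$ in the same way from $K_t^{-1}$. We claim that
for every edge $wb$,
\begin{equation}\label{e:tensor}
\mathbf g_n(b)\otimes\mathbf f_n(w)\longrightarrow\mathbf g(b)\otimes\mathbf f(w).
\end{equation}
All the determinants \eqref{e:det} converge. The determinant for the two edges
$wb$ and $w_lb_{l'}$, with $l\ne l'$, gives the off-diagonal entries of
\eqref{e:tensor}. Next expand the determinant for $wb$, $w_2b_1$ and $w_3b_2$.
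The $(2,2)$ entry appears with coefficient $\pm\bP(w_3b_1)$, whose limit is
nonzero, and all other terms are already known to converge. By symmetry this
proves \eqref{e:tensor}.

By \eqref{e:asym}, the vectors $\mathbf g(b)$ and $\mathbf f(w)$ are nonzero
outside a large hexagon. The part of the honeycomb outside that hexagon is
connected. Applying \eqref{e:tensor} from edge to edge, we find a single
sequence of scalars $c_n$ such that $\mathbf f_n(w)/c_n\to\mathbf f(w)$ for all
$w$ there.

Let $B$ be the set of black vertices in a much larger ball. For both
$K^{-1}=K_n^{-1}$ and $K^{-1}=K_t^{-1}$, the identity $K^{-1}K=1$ gives
\[
t^{b_1}=\sum_wK^{-1}(b_1,w)\sum_{b\in B,\ b\sim w}t^b .
\]
Since $t_1+t_2+t_3=0$, the inner sum vanishes unless $w$ is near the boundary of
the ball. Dividing the identity for $K_n^{-1}$ by $c_n$ shows that $c_n\to1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:wave}]
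After passing to a subsequence and translating, we may assume that
$G_n(b_1)\ne0$. Then $\Gamma_n\setminus\{w_n^*,b_1\}$ has a perfect matching
$M$.

We first find an exterior white vertex $w'_n$ such that
\[
\Gamma_n'=\Gamma_n\setminus\{b_1,b_2,w_n^*,w_n'\}
\]
has a perfect matching. Let $b_2-e_l$ be the partner of $b_2$ in $M$, and choose
$s\notin\{l,2\}$. Start at $b_2-e_l$, and alternate between a step by $e_s$ and
a step along $M$. The coordinate $\langle\cdot,e_s\rangle$ increases at every
step. At the black vertices visited it exceeds its values at $b_1$ and $b_2$, so
the walk avoids these two vertices. It stops at a white vertex $w_n'$ whose edge
of type $s$ is missing from $\Gamma_n$, so $w_n'$ is exterior. Switching $M$
along the walk gives a perfect matching of $\Gamma_n'$.

Put $B=\{b_1,b_2\}$ and $W=\{w_n^*,w_n'\}$. By Lemma~\ref{l:kast} and Jacobi's
identity for minors, the $2\times2$ block $K_n^{-1}(B,W)$ is invertible. Define
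the row vector
\[
a_n(b)=K_n^{-1}(b,W)\,K_n^{-1}(B,W)^{-1}.
\]
It satisfies
\begin{equation}\label{e:Ga}
G_n(b)=a_n(b)\cdot\big(G_n(b_1),G_n(b_2)\big).
\end{equation}
The inverse adjacency matrix of $\Gamma_n'$ is the Schur complement
$K_n^{-1}(b,w)-a_n(b)K_n^{-1}(B,w)$. When $wb$ is an edge, this number and
$K_n^{-1}(b,w)$ are both probabilities, by Lemma~\ref{l:kast}. Hence
\begin{equation}\label{e:one}
|a_n(b)\,K_n^{-1}(B,w)|\le1\qquad\text{for the three neighbors }w=b-e_k .
\end{equation}

For $a=(a_1,a_2)\in\mathbb R^2$ and $w=b-e_k$, formula \eqref{e:asym} gives
\[
a\,K_t^{-1}(B,w)=\frac1\pi\Im\frac{(a_1/t_1+a_2/t_2)\,t_k\,t^{-b}}{\ell(-b)}
+O\big(|a|\,|t^{-b}|\,|b|^{-2}\big).
\]
The ratios of the $t_k$ are not real. So when $|b|$ is large, this expression
has modulus at least $c|a|\,|t^{-b}|/|b|$ for some $k$. By \eqref{e:one} and
Lemma~\ref{l:entries},
\[
\limsup_{n\to\infty}|a_n(b)|\le C|b|\,|t^b|
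\qquad\text{for all $b$ outside a finite set.}
\]

Normalize $G_n$ so that $|G_n(b_1)|+|G_n(b_2)|=1$. By \eqref{e:Ga}, the sequence
$G_n(b)$ is bounded for each $b$ outside a finite set. The equation
$\sum_kG_n(w+e_k)=0$, which holds at each fixed $w$ for large $n$, extends this
to every $b$. So a subsequence converges to a nonzero solution $G$ on the whole
honeycomb, with $|G(b)|\le C(1+|b|)|t^b|$.

The function $\widehat G(b)=G(b)/|t^b|$ is tempered and satisfies
$\sum_k|t_k|\widehat G(w+e_k)=0$. The symbol of this equation vanishes at
exactly two points of the torus, because a triangle with given side lengths has
two orientations. The Fourier transform of $\widehat G$ is supported on these
two points. Hence $G=\Re(g\,t^b)$ for a polynomial $g$, and the growth bound
makes $g$ affine. The statement for rows follows by the reflection
$x\mapsto-x$, which exchanges the two colors and preserves $\mu_t$.
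\end{proof}

\section{Linear Response}\label{s:response}

\subsection{The conjugate current}

For an edge $e=wb$ far from the boundary of a filled graph, define
\begin{equation}\label{e:current}
I(e)=K^{-1}(b+v_3,w).
\end{equation}
Since $KK^{-1}=K^{-1}K=1$, the values of $I$ at each vertex sum to zero. For $e$
of type $2$, $I(e)$ is the probability of the edge from $w$ to $w+e_1$. For $e$
of type $3$, it is $-J_2(w-e_2)$. For $e$ of type $1$, it is minus the sum of
these two values at $w$. By \eqref{e:Jprob},
\begin{equation}\label{e:Psi}
I(e)=\Psi\big(\E\psi_{e,1},\dots,\E\psi_{e,r}\big),
\end{equation}
where each $\psi_{e,l}$ indicates the presence of one or two edges of a hexagon
next to $e$. The rational function $\Psi$ depends only on the type of $e$, and
it is smooth at the values taken under any $\mu_t$. The right sides of
\eqref{e:current} and \eqref{e:Psi} also agree when edges far from $e$ carry
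positive weights.

We use \eqref{e:Psi} to define $I$ for a general measure on tilings. For a given
site $p$, let $\dot I$ be the derivative at $z=0$ of $I$ under the measure
proportional to $e^{zh(p)}\bP$.

Fix a hexagon $Q\subset\fL$ and lattice hexagons $Q_n$ as after
Theorem~\ref{t:local}. Fix concentric discs $D_r$, $1\le r\le3$, with radii
proportional to $r$, such that $\overline{D_3}$ lies in the interior of $Q$.

\begin{proposition}\label{p:response}
Let $Y$ be the sum of the heights at a fixed number of sites outside $nQ$. Let
$W$ be either $Y$ or $e^{zY}/\E e^{zY}$ with a fixed $z>0$, and put
$u_n(f)=\Cov(h(f),W)$. Suppose that $\limsup\|u_n\|_{L^1(Q)}\le A<\infty$. Then
every subsequence has a further subsequence along which the following hold.
\begin{enumerate}
\item The functions $u_n$ converge uniformly on $D_1$ to a harmonic function $u$
with $0\le u\le CA$. The constant $C$ depends only on $Q$, the discs and $H$.
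\item If $W=h(p_n)$, then for each $k$, the step function equal to $n\dot I(e)$
on the rescaled lozenge of each edge $e$ of type $k$ converges weakly on $D_1$
to $\Re(2\xi\,\partial u)(v_k)$.
\end{enumerate}
\end{proposition}

\subsection{A single flip}

By Theorem~\ref{t:ckp} we can choose $\varepsilon_n\to0$ such that, outside an
event of probability $e^{-n^{3/2}}$, we have
$|h(f)-nH(f/n)|\le\varepsilon_nn$ on $Q_n$. Call a height function with this
property \emph{good}. Let $\E_h$ denote the uniform average over height
functions on $Q_n$ that agree with $h$ on $\partial Q_n$.

A \emph{good flip} is a pair of good height functions $h$ and $h+\one_v$ with
$v\in\partial Q_n$. Its \emph{response} is
\[
\delta[\psi]=\E_{h+\one_v}\psi-\E_h\psi ,
\]
and we put $u(f)=\delta[h(f)]$. By the FKG inequality, $u\ge0$.

Let $S$ consist of $v$ and the interior sites of $Q_n$. The height functions
that agree with $h$ outside $S$ correspond to the matchings of a filled graph
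$\Gamma$. This graph is the union of the hexagons around the sites of $S$, less
the vertices that $h$ matches along other edges. Let $e^*=w^*b^*$ cross a
segment from $v$ to a site outside $Q_n$. Both ends of $e^*$ are exterior.

Conditioning on the two values of $\one_{e^*}$ gives the two measures $\E_h$ and
$\E_{h+\one_v}$. This has two consequences. First, by Theorem~\ref{t:local},
along any sequence of good flips, the matching of $\Gamma$ seen from $nx_n$
converges locally to $\mu_{t(x)}$ whenever $x_n\to x\in\overline{D_3}$. Second,
$\delta$ is a multiple of the derivative of the expectation with respect to the
weight of $e^*$. The same multiple of the derivative of $K^{-1}$ has rank one:
\begin{equation}\label{e:rankone}
\delta K^{-1}(b,w)=G(b)F(w),\qquad
G=K^{-1}(\cdot,w^*),\quad F=\mathrm{const}\cdot K^{-1}(b^*,\cdot).
\end{equation}

Consider the edge functions $F(w)G(b)$ and $F(w)G(b+v_3)$. Away from
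$\partial Q_n$, each sums to zero at every vertex. Such a function defines a
closed, piecewise constant $1$-form in the variable $x$: on each triangle, the
value of the form on $v_k/n$ is the value of the function on the edge of type
$k$. By \eqref{e:height} and \eqref{e:rankone}, the first form is $du$. We call
the second $\sigma$. It is the response of the current $I$.

Fix a smooth probability density $\chi$ supported in the unit disc, and let
$\chi_\rho$ be its rescaling to radius $\rho$. For a large constant $L$, put
\[
U=u*\chi_{L/n},\qquad E=\Re(2\xi\,\partial U)-\sigma*\chi_{L/n},
\]
and let $\cM(x)^4$ be the average of $|dU|^4$ over the disc of radius $L/n$
about $x$.

\begin{lemma}\label{l:CR}
There are $C$ and $L_0$ such that, for $L\ge L_0$ and $n\ge n_0(L)$, every good
flip and every $x\in D_3$ satisfy
\begin{equation}\label{e:CR}
|E(x)|\le\frac CL\,\cM(x),\qquad
\max_{|w-nx|,\,|b-nx|\le2L}n\,|F(w)G(b)|\le C\,\cM(x).
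\end{equation}
\end{lemma}

\begin{lemma}\label{l:energy}
After increasing $L_0$ and $n_0(L)$, every good flip satisfies
\[
\|dU\|_{L^4(D_2)}\le C\|u\|_{L^1(Q_n/n)}+n^{-10},
\]
with $C$ independent of $L$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:CR}]
Suppose that \eqref{e:CR} fails, for a fixed $L$, along a sequence of good flips
and points $x_n\to x$. We work in lattice units around $nx_n$. Neither $F$ nor
$G$ vanishes identically within distance $3L$ of that point, since otherwise all
terms in \eqref{e:CR} vanish. Both inequalities are homogeneous in $F$ and in
$G$, and they involve only finitely many of their values. By
Lemma~\ref{l:wave}, it therefore suffices to prove them, with a smaller constant
independent of $L$, for
\[
F(w)=\Re\big(\tilde g(w)t^{-w}\big),\qquad G(b)=\Re\big(g(b)t^b\big).
\]
Here $g$ and $\tilde g$ are nonzero affine functions, and $t=t(x)$ ranges over a
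compact set.

Let $B_L$ be the disc of radius $L$, and put
$\Lambda=\sup_{B_L}|g|\cdot\sup_{B_L}|\tilde g|$. For an edge $wb$ of type $k$,
\[
F(w)G(b)=\tfrac12\Re\big(\tilde g(w)g(b)\,t_k\big)
+\tfrac12\Re\big(\overline{\tilde g(w)}\,g(b)\,t_k\,(t/\bar t)^w\big).
\]
For $F(w)G(b+v_3)$, the same formula holds with $\xi\,g(b+v_3)$ in place of
$g(b)$. The unimodular factor $(t/\bar t)^w$ is multiplied by
$\xi/\bar\xi\ne1$ when $w$ is shifted by $v_3$. So, by summation by parts, the
second term contributes $O(\Lambda/L)$ after convolution with $\chi_L$. With
$\lambda=\frac12(\tilde gg)*\chi_L$, we obtain on $B_L$
\[
dU=\Re(\lambda\ell)+O(\Lambda/L),\qquad
\sigma*\chi_L=\Re(\xi\lambda\ell)+O(\Lambda/L).
\]
In particular $E=O(\Lambda/L)$.

Convolution with $\chi$ is injective on polynomials. By scaling and compactness,
the average of $|\lambda|^4$ over $B_L$ is therefore at least $c\Lambda^4$, with
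$c$ independent of $L$. Hence $\cM\ge c\Lambda$ for $L\ge L_0$. Finally,
$|F(w)G(b)|\le C\Lambda$ for each edge $wb$ in $B_{2L}$. For a non-adjacent pair
at distance $\rho$, the same bound holds up to a factor $|t^{b-w}|\le C^{\rho}$.
This proves the first inequality in \eqref{e:CR}, and the second with a constant
that may depend on $L$.
\end{proof}

As the proof shows, the constant in the second inequality of \eqref{e:CR} is
allowed to depend on $L$; we write $C_L$ for such constants. Only the constant
in the first inequality needs to be independent of $L$.

\begin{proof}[Proof of Lemma~\ref{l:energy}]
Put $\cL U=d\,\Re(2\xi\,\partial U)$. By Theorem~\ref{t:ko}, in a holomorphic
coordinate $\cL U$ equals $-(\Im\xi)\,\Delta U$ times the area form. Thus $\cL$
is an elliptic operator in divergence form with smooth coefficients, and its
solutions are the harmonic functions. Since $\sigma$ is closed,
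\begin{equation}\label{e:pde}
\cL U=dE .
\end{equation}
The interior $L^4$ estimate \cite[Chapter 7]{GM}, applied on small discs and
summed, gives for $2\le r<r'\le3$
\[
\|dU\|_{L^4(D_r)}\le C\|E\|_{L^4(D_{r'})}+C(r'-r)^{-3}\|U\|_{L^1(D_{r'})} .
\]
Write $N(r)=\|dU\|_{L^4(D_r)}$. By Fubini's theorem,
$\|\cM\|_{L^4(D_r)}\le N(r+CL/n)$. So, if $L_0$ is large enough, \eqref{e:CR}
gives
\[
N(r)\le\tfrac12N(r')+C(r'-r)^{-3}\|u\|_{L^1(Q_n/n)}
\qquad\text{whenever }r'-r\ge n^{-1/2}.
\]
Iterate this along $r_l=3-1/l$ for $1\le l\le n^{1/5}$. The series
$\sum2^{-l}l^6$ converges. The remainder is at most $C2^{-n^{1/5}}N(3)$, and
$N(3)\le Cn$ because the increments of $u$ between neighboring sites are at most
$1$.
\end{proof}

\subsection{Summing over flips}

\begin{proof}[Proof of Proposition~\ref{p:response}]
After adding a constant to $W$ in the case $W=Y$, we have $W>0$,
$\E W\le Cn$ and $W/\E W\le e^{Cn}$. Let $\bP'=(W/\E W)\,\bP$. Since $W$ is
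increasing, the FKG inequality and Strassen's theorem give a coupling of
$h\sim\bP$ and $h'\sim\bP'$ with $h\le h'$. Both are good outside an event of
probability $e^{-2n}$, for large $n$.

Join $h$ to $h'$ by at most $Cn^3$ flips. If $h$ and $h'$ are good, so are all
the intermediate height functions. Under both $\bP$ and $\bP'$, the conditional
law in $Q_n$, given the heights on $\partial Q_n$, is uniform. Hence, for every
function $\psi$ of the heights in $Q_n$,
\begin{equation}\label{e:sum}
\Cov(\psi,W)=\E W\cdot\E\Big[\one_{h,h'\text{ good}}
\sum_{\text{flips on }\partial Q_n}\delta[\psi]\Big]
+O\big(e^{-n}\|\psi\|_\infty\big).
\end{equation}

Let $\bar u,\bar U,\bar\sigma,\bar E$ be obtained by summing and averaging
$u,U,\sigma,E$ as in \eqref{e:sum}. Then $u_n-\bar u\to0$ uniformly on $Q_n/n$,
and $\cL\bar U=d\bar E$. The response $u$ of every flip is nonnegative, so the
$L^1$ norms of these responses add up to that of $\bar u$. The error terms
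$n^{-10}$ add up to $O(n^{-6})$. By Lemmas~\ref{l:CR} and~\ref{l:energy} and the
triangle inequality,
\begin{equation}\label{e:total}
\|d\bar U\|_{L^4(D_2)}\le CA+o(1),\qquad
\|\bar E\|_{L^4(D_1)}\le\frac{CA}L+o(1).
\end{equation}
For a single flip and $x\in D_1$, the second bound in \eqref{e:CR} gives
\[
|u-U|(x)\le C_L\,n^{-1}\cM(x)\le C_L\,n^{-1/2}\|dU\|_{L^4(D_2)} .
\]
Summing over flips, we see that $\bar u-\bar U\to0$ uniformly on $D_1$, for each
fixed $L$.

By \eqref{e:total} with $L=L_0$ and Morrey's inequality, a subsequence of $u_n$
converges uniformly on $D_1$ to a function $u$ with $0\le u\le CA$. For every
$L\ge L_0$, the functions $\bar U$ then converge to $u$ weakly in
$W^{1,4}(D_1)$. So $\cL u$ is the differential of a form whose $L^4$ norm is at
most $CA/L$. Letting $L\to\infty$ gives $\cL u=0$, which proves (1).

In the same way, $\bar\sigma$ is bounded in $L^4(D_1)$, and any weak limit of it
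is within $CA/L$ of $\Re(2\xi\,\partial u)$ for every $L$. Therefore
$\bar\sigma\to\Re(2\xi\,\partial u)$ weakly.

To prove (2), we compare $\bar\sigma$ with $\dot I$. By the chain rule in
\eqref{e:Psi},
\[
\dot I(e)=\sum_lc_l(e)\Cov(\psi_{e,l},W),\qquad
F(w)G(b+v_3)=\sum_lc_l'(e)\,\delta[\psi_{e,l}].
\]
Here $c_l$ and $c_l'$ are the partial derivatives of $\Psi$ at the local
statistics of $\sR_n$ and of $\Gamma$, respectively. By Theorem~\ref{t:local},
$c_l-c_l'\to0$, uniformly over $D_1$ and over good flips. Each
$\delta[\psi_{e,l}]$ is the derivative of a minor of $K^{-1}$ with bounded
entries. So \eqref{e:rankone} and \eqref{e:CR} bound
$n|\delta[\psi_{e,l}]|$ by $C_{L_0}\cM$, and the sum of these bounds over flips
is bounded in $L^4(D_1)$. By \eqref{e:sum}, the step function in (2) differs
from $\bar\sigma(v_k)$ by $o(1)$ in $L^4(D_1)$.
\end{proof}

\section{Convergence to the Gaussian Free Field}\label{s:gff}

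In this section Assumption~\ref{a:frozen} is in force. For $p\in\fL$, we denote
by $p_n$ any sequence of sites with $p_n/n\to p$.

\begin{proposition}\label{p:two}
We have $\Cov(h(nx),h(p_n))\to\cG(x,p)/\pi$, locally uniformly in
$x\in\fL\setminus\{p\}$.
\end{proposition}

\begin{proposition}\label{p:higher}
If $m\ge2$ and $p_1,\dots,p_m\in\fL$ are distinct, then
$\kappa\big(h(nx),h(p_{1,n}),\dots,h(p_{m,n})\big)\to0$, locally uniformly in
$x\in\fL\setminus\{p_1,\dots,p_m\}$.
\end{proposition}

\subsection{The covariance}

\begin{proof}[Proof of Proposition~\ref{p:two}]
By Proposition~\ref{p:cov}, Lemma~\ref{l:entries} and \eqref{e:minJ}, every
$q\in\fL$ satisfies
\begin{equation}\label{e:L1}
\limsup_{n\to\infty}\ n^{-2}\sum_f\Cov(h(f),h(q_n))\le C\min_k\theta_k(q),
\end{equation}
with $C$ independent of $q$. Take $q=p$. By Proposition~\ref{p:response} and a
diagonal argument, every subsequence of $\Cov(h(\cdot),h(p_n))$ has a further
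subsequence that converges locally uniformly on $\fL\setminus\{p\}$. Its limit
$u$ is nonnegative and harmonic. It suffices to show that
$u=\cG(\cdot,p)/\pi$.

\emph{Step 1: the boundary condition.}
Fix a hexagon $Q$ and discs $D_r$ with $p\in D_1$. For $q\in\fL\setminus Q$,
apply Proposition~\ref{p:response} with $W=h(q_n)$, and use \eqref{e:L1}. This
gives
\[
u(q)=\lim\Cov(h(p_n),h(q_n))\le C\min_k\theta_k(q),
\]
with $C$ independent of $q$. So $u$ tends to zero at $\partial\fL$. By
B\^ocher's theorem and the maximum principle, $u=c\,\cG(\cdot,p)$ for some
$c\ge0$.

\emph{Step 2: the constant.}
Follow the lattice line from $p_n$ in the direction $-v_3$ until it reaches the
boundary. Give weight $e^z$ to the edges crossing this segment, and call the
weighted adjacency matrix $K_z$. By \eqref{e:height}, the corresponding measure
is proportional to $e^{zh(p_n)}\bP$. Define
\[
I_z(wb)=K_z(w,b)\,K_z^{-1}(b+v_3,w).
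\]
Near an edge that is not close to $p_n$, the weights can be made equal to $1$ by
a gauge transformation that is invariant under translation by $v_3$. Such a
transformation does not change $I_z$. Hence $I_z$ is given by \eqref{e:Psi} at
these edges, and its derivative at $z=0$ is $\dot I$.

Restrict attention to a small disc around $p$ contained in $\fL$. There $I_z$
sums to zero at each black vertex. At a white vertex $w$, its sum is
\[
\sum_b\big(K_z(w,b)-K_z(w+v_3,b+v_3)\big)\,K_z^{-1}(b+v_3,w).
\]
The only nonzero term comes from the edge crossing the segment from $p_n-v_3$ to
$p_n$. It equals $(e^z-1)\,K_z^{-1}(p_n-e_2,\,p_n+e_2)$.

Let $\varphi$ be a smooth function supported in the disc and equal to $1$ near
$p$. Summing against $\varphi$ and differentiating at $z=0$, we obtain
\begin{equation}\label{e:flux}
\sum_{wb}\dot I(wb)\,\big(\varphi(b/n)-\varphi(w/n)\big)=J_2(p_n).
\end{equation}
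The right side tends to $J_2(t(p))=|\Im\xi(p)|/\pi$.

Put $\beta=\Re(2\xi\,\partial u)$. By Proposition~\ref{p:response}(2) and a
partition of unity on the support of $d\varphi$, the left side of
\eqref{e:flux} tends to $\int\sum_k\beta(v_k)\,d\varphi(e_k)$. We have
$\sum_kv_k\otimes e_k=v_2\otimes v_1-v_1\otimes v_2$, so this limit is
$\pm\int d\varphi\wedge\beta$. Since $\beta$ is closed away from $p$, it equals
$\pm\oint\beta$ along a small loop around $p$.

The form $2\partial u$ has a simple pole at $p$ with residue $-c/2\pi$. Hence
$|\oint\beta|=c\,|\Im\xi(p)|$, and therefore $c=1/\pi$.
\end{proof}

\subsection{Higher cumulants}

\begin{proof}[Proof of Proposition~\ref{p:higher}]
Put $\fL'=\fL\setminus\{p_1,\dots,p_m\}$, and let $Y=Y_S$ be as in
\eqref{e:polar}. By Propositions~\ref{p:cum} and~\ref{p:two}, the functions
$R_Y(z,\cdot)$ are bounded on compact subsets of $\fL'$, uniformly in $n$ and in
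$|z|\le1/m$.

For real $z>0$ we have $R_Y(z,f)=\Cov(h(f),e^{zY}/\E e^{zY})$, so
Proposition~\ref{p:response} applies. Every subsequence therefore has a further
subsequence along which $R_Y(z,\cdot)$ converges locally uniformly to a harmonic
function, for all $S$ and all rational $z\in(0,1/m)$.

By Cauchy's estimates, each Taylor coefficient in $z$ is approximated by finite
differences at such $z$, uniformly in $n$. So the coefficients also converge to
harmonic functions. By \eqref{e:polar}, the cumulant converges locally uniformly
on $\fL'$ to a harmonic function $\kappa_\infty$.

By \eqref{e:cum}, $|\kappa_\infty(x)|\le C\sum_l\cG(x,p_l)$. Thus
$\kappa_\infty$ tends to zero at $\partial\fL$. Cumulants are symmetric, so we
may also apply \eqref{e:cum} with $p_{l,n}$ in the role of $q$. This gives, for
each $l$,
\[
|\kappa_\infty(x)|\le C\,\cG(x,p_l)+C\sum_{l'\ne l}\cG(p_{l'},p_l).
\]
Since $m\ge2$, these bounds show that $\kappa_\infty$ is bounded near each of
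the points $p_1,\dots,p_m$. Its singularities are therefore removable, and
$\kappa_\infty=0$ by the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Each $h_n^\circ(x_a)$ is a convex combination of the centered heights at three
sites. By multilinearity and Propositions~\ref{p:two} and~\ref{p:higher}, the
joint cumulants of order two converge to $\cG(x_a,x_b)/\pi$, and those of higher
order at distinct points converge to zero. The cumulants of order one vanish by
centering. The expansion of moments in cumulants now gives \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:polygon}]
Combine Theorems~\ref{t:adpz} and~\ref{t:main}.
\end{proof}

\end{document}
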